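\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype,tcolorbox,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf1}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}

\title{Correlation decay and deterministic counting throughout uniqueness\\ on graphs of large girth}
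\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the hard-core model, Weitz proved that uniqueness on the $\Delta$-regular tree implies both correlation decay and a deterministic counting algorithm on all graphs of maximum degree $\Delta$. With more than two spins the first implication is false, and the general algorithmic techniques need correlation decay under arbitrary pinnings, which uniqueness does not supply. We prove both implications for \emph{every} permissive spin system, once short cycles are excluded. If the Gibbs measure on the tree is unique and linearly stable, then there is a constant $g$ with the following properties.
\begin{enumerate}
\item[(1)] On every $\Delta$-regular graph of girth at least $g$, finite or infinite, the Gibbs measure is unique and boundary influences decay exponentially.
\item[(2)] On every finite such graph, the partition function has no complex zeros near the given weights, it has a deterministic fully polynomial approximation scheme, and the Gibbs distribution can be sampled in polynomial time.
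\end{enumerate}
The first statement and the counting results extend to inhomogeneous systems on irregular graphs. For the Potts model, all the results hold on large-girth graphs of maximum degree $\Delta$ in the whole open uniqueness interval, ferromagnetic and antiferromagnetic.

The proof builds the Gibbs distribution one edge at a time, by local moves that are exact on trees. We show that the errors made on a graph with cycles form a convergent cluster expansion around this process, even though the process itself is far from a product measure.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G=(V,E)$ be a graph of maximum degree at most $\Delta\ge3$. A $q$-state \emph{spin system} on $G$ consists of fields $h_v(a)>0$ and interactions $A_{uv}(a,b)=A_{vu}(b,a)\ge0$, for $a,b\in[q]$. When $G$ is finite, its Gibbs distribution and partition function are
\begin{equation}\label{eq:model}
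 \mu(\sigma)=\frac1Z\prod_{v\in V}h_v(\sigma_v)\prod_{uv\in E}A_{uv}(\sigma_u,\sigma_v),
 \qquad
 Z=\sum_{\sigma\in[q]^V}\prod_{v\in V}h_v(\sigma_v)\prod_{uv\in E}A_{uv}(\sigma_u,\sigma_v).
\end{equation}
The system is \emph{permissive} if, whatever the spins of the neighbors of a vertex, some spin at that vertex has positive weight. The Gibbs distribution $\mu_\Lambda^\tau$ in a finite set $\Lambda$ is then defined for every boundary condition $\tau$. The system is \emph{homogeneous} if all vertices carry the same field and all edges carry the same symmetric matrix. The main example is the Potts model, in which a monochromatic edge has weight $w\ge0$ and every other edge has weight $1$. It is ferromagnetic for $w>1$, antiferromagnetic for $w<1$, and counts proper colorings at $w=0$.

A homogeneous system is in \emph{uniqueness} on the $\Delta$-regular tree $\T_\Delta$ if the influence of the spins at depth $r$ on the root tends to zero, uniformly over their values. The Gibbs measure on $\T_\Delta$ is then a reversible tree-indexed Markov chain. Let $\lambda$ be the second largest absolute value of an eigenvalue of its transition matrix. We speak of \emph{stable uniqueness} if in addition
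\[
 (\Delta-1)\lambda<1 .
\]
This is linear stability of the fixed point of the tree recursion. It excludes critical points such as that of the Ising model, where influences do not decay exponentially even on the tree.

A central question in approximate counting is how much uniqueness on the tree says about other graphs. For the hard-core model the answer is complete. Weitz~\cite{Wei06} showed that it implies uniqueness on every graph of maximum degree $\Delta$, and a deterministic fully polynomial time approximation scheme (FPTAS) for $Z$. For more than two spins the picture is different. Sly~\cite{Sly08} constructed a system that has uniqueness on $\T_\Delta$ but not on some other $\Delta$-regular graph, and there are obstructions to extending Weitz's reduction to the Potts model~\cite{LMP24}.

This leaves graphs of large girth as the natural setting for a general theorem. Chen, Liu, Mani and Moitra~\cite{CLMM23} proved rapid mixing of Glauber dynamics on such graphs from spatial mixing on trees under \emph{all pinnings}, that is, after fixing the spins of an arbitrary set of vertices. Their result covers colorings with $q\ge\Delta+3$, and Chen, Feng, Guo, Zhang and Zou~\cite{CFGZZ} obtained an FPTAS in the same range. Control under all pinnings is a real restriction. Blanca, Gheissari, Park and Zhang~\cite{BGPZ26} showed that it fails for the ferromagnetic Potts model inside uniqueness, already on trees. They nevertheless proved rapid mixing for that model on random regular graphs throughout uniqueness, using its random-cluster representation.

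Their work suggests that uniqueness alone should suffice, with no pinnings and no special structure. We prove this for correlation decay and for counting, on worst-case graphs of constant girth. Our first result says that short cycles are essential to any example like Sly's in the stable regime.

\begin{theorem}\label{thm:uniq}
Fix $\Delta\ge3$ and a permissive homogeneous spin system in stable uniqueness on $\T_\Delta$. There are $g,C,c>0$ such that on every finite or infinite $\Delta$-regular graph of girth at least $g$, for all finite $S\subseteq\Lambda\subseteq V$ and all boundary conditions $\tau,\tau'$,
\begin{equation}\label{eq:wsm}
 \big\|\mu_\Lambda^\tau(\sigma_S\in\cdot)-\mu_\Lambda^{\tau'}(\sigma_S\in\cdot)\big\|_{\rm TV}
 \le C^{|S|}e^{-c\dist(S,V\setminus\Lambda)} .
\end{equation}
In particular, the Gibbs measure on every such graph is unique.
\end{theorem}

Our second result rules out phase transitions in the sense of complex zeros, and gives algorithms. In all algorithmic statements the weights are rational.

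\begin{theorem}\label{thm:count}
Under the assumptions of Theorem~\ref{thm:uniq}, there are $g,\delta>0$ such that the following hold for all $n$-vertex $\Delta$-regular graphs of girth at least $g$.
\begin{enumerate}[(i)]
\item The partition function remains nonzero if each number $h_v(a)$ and $A_{uv}(a,b)$ is multiplied by its own factor $e^{\kappa}$, with $\kappa\in\mathbb C$ and $|\kappa|\le\delta$.
\item A deterministic algorithm computes $Z$ within a factor $1\pm\varepsilon$ in time $(n/\varepsilon)^{O(1)}$.
\item A randomized algorithm samples from $\mu$ within total variation distance $\varepsilon$ in time $(n/\varepsilon)^{O(1)}$.
\end{enumerate}
\end{theorem}

Let $\beta_u(q,\T_\Delta)$ be the uniqueness threshold of the ferromagnetic Potts model, in the parametrization $w=e^\beta$. On the antiferromagnetic side, the threshold was determined by Jonasson~\cite{Jon02} for $w=0$ and recently by Wu, Xu and Yang~\cite{WXY26} in general. Combining these with our theorems gives the following.

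\begin{corollary}\label{cor:potts}
Let $q\ge2$, $\Delta\ge3$ and $w\ge0$ satisfy
\[
 1-q/\Delta<w<e^{\beta_u(q,\T_\Delta)} .
\]
Then the conclusions of Theorems~\ref{thm:uniq} and~\ref{thm:count} hold for the Potts model on all graphs of maximum degree at most $\Delta$ and girth at least $g(q,\Delta,w)$.
\end{corollary}

Neither end of the interval can be extended in Theorem~\ref{thm:uniq}, since the tree is an admissible graph. For even $q\ge4$, the left end is also the point below which approximating $Z$ is NP-hard on triangle-free $\Delta$-regular graphs~\cite{GSV15}. The corollary includes colorings with $q\ge\Delta+1$. At $q=\Delta+1$ the Glauber dynamics need not even be irreducible.

The proofs do not use homogeneity, and we carry them out for individual instances. Lift the spin system from $G$ to its universal cover $\T$, the tree of non-backtracking walks (one tree for each component). Consider the following two conditions.
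\begin{enumerate}
\item[(U)] There is a sequence $\varepsilon_r\to0$ such that, for every $x\in\T$, any two boundary conditions at distance $r$ from $x$ give marginals at $x$ within total variation distance $\varepsilon_r$.
\item[(S)] There is an integer $K\ge1$ such that $\sum_{y:\dist(x,y)=K}\rho(x,y)\le\frac12$ for every $x\in\T$.
\end{enumerate}
Here $\rho(x,y)$ is the maximal correlation between a function of $\sigma_x$ and a function of $\sigma_y$, under the Gibbs measure on $\T$. That measure is unique by (U).

\begin{theorem}\label{thm:general}
Fix $q,\Delta,B,K$ and a sequence $\varepsilon_r\to0$. There is $g$ with the following property. Consider the permissive systems whose nonzero weights lie in $[1/B,B]$, which satisfy \textup{(U)} and \textup{(S)}, and whose graph has maximum degree at most $\Delta$ and girth at least $g$. All of them satisfy~\eqref{eq:wsm}, and the finite ones satisfy parts \textup{(i)} and \textup{(ii)} of Theorem~\ref{thm:count}, with uniform constants.
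\end{theorem}

In words, on a graph of large girth, uniformly stable convergence of belief propagation already implies an FPTAS.

We mention some further related work. In uniqueness, $\log Z$ is given by the Bethe formula up to an error $o(n)$ as the girth tends to infinity~\cite{BG08,DMS13}. An FPTAS needs an error $o(1)$ at a fixed girth. On \emph{random} regular graphs, Potts samplers with polynomially small error were given in~\cite{BGGSVY20}, and zero-freeness has recently been proved beyond uniqueness~\cite{CWZ26}. When the parameters are sufficiently large, there are results for the ferromagnetic Potts model on all graphs~\cite{CDFKPY}, and for colorings and other systems at girth five~\cite{CL26}. Narang~\cite{Nar26} gives algorithms for $\#\mathrm{BIS}$-hard problems under assumptions on the threshold rank or the girth.

\begin{remark}
Our results have three limitations. The girth $g$ and the exponent of the running time are not explicit, and they deteriorate near the threshold. Critical points are excluded. Finally, we prove no bound on the mixing time of Glauber dynamics; our sampler is a different algorithm.
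\end{remark}

\subsection{Proof ideas}

\subsubsection{Warm-up: building the Gibbs distribution on a tree}

After a change of gauge, every forest has partition function $1$, and the graph with no edges has independent spins. We insert the edges one at a time. To insert $e=uv$, we redraw the spin of $v$ given that of $u$, and then repair the subtree behind $v$.

A repair at a vertex $y$ resamples the spins up to a large distance $R$ from $y$, and tries to keep the spins at distance exactly $R$. We group those spins into blocks of a fixed height. By uniqueness, each block acts on the upper part of the subtree as a weak field, whatever its values. We use this to construct a repair that changes at most one block, with a probability that is summable and small by linear stability. The vertices of a changed block are repaired recursively. The only spins on which we ever condition lie at one common depth, so arbitrary pinnings never arise. The outcome is the following.

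\smallskip
\begin{tcolorbox}[colback=white,colframe=black,boxrule=0.5pt,arc=0pt]
\noindent\textbf{Local insertion.} In stable uniqueness, an edge can be inserted into a forest exactly, by a random local move. The region that the move reads is contained in a subcritical branching process, and this process does not depend on the current spins.
\end{tcolorbox}

\subsubsection{Graphs with cycles}

On a graph of girth $g$ we abort a move before it can see a cycle, and compensate with a weight. This gives an exact formula for $Z$ as the expectation of a product of weights, one for each edge. Each weight equals $1$ except with a probability $\delta$ that tends to zero as $g\to\infty$. On its own, this suggests only an error of order $\delta n$ in $\log Z$.

To do better we insert the edges in random order. The weight of an edge then depends on a backward history that is typically of bounded size, with bounds that do not depend on $g$. Hence the rare nontrivial weights form a dilute polymer gas. One difficulty remains. Knowing a history means knowing that no distant move reached it, and these non-local absence conditions prevent factorization. Expanding all of them diverges. We expand only those that concern long moves, and keep the others as probabilities. The resulting expansion converges, which gives zero-freeness and~\eqref{eq:wsm}. The algorithms follow by polynomial interpolation~\cite{Bar16,PR17}.

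Several ingredients have precedents. Edge-by-edge sampling on random graphs is due to Efthymiou~\cite{Eft16}; see also~\cite{BGGSVY20}. Recursive couplings on spheres appear in~\cite{CLMM23}. The use of uniqueness at one fixed large radius, in place of control under pinnings, follows the exploration in~\cite{BGPZ26}. Contraction under weak boundary fields is the mechanism of robust reconstruction~\cite{JM04}. Backward histories are used in~\cite{NO08,LS16}, and complex perturbations of Markov kernels in~\cite{LWYY25}.

\subsection{AI disclosure}
This paper, including its proofs, was written by an AI system. It has not been refereed.

\section{Proof of the main theorems}\label{sec:skeleton}

We work under the assumptions of Theorem~\ref{thm:general}. Constants $C,c>0$ depend only on $q,\Delta,B,K$ and $(\varepsilon_r)$, and may change from line to line. In this section we state the two main ingredients and deduce all the results from them.

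\subsection{Normalizing the weights}\label{sec:normal}

Belief propagation acts on probability vectors $\phi_{u\to v}$, indexed by directed edges, through
\[
 \phi_{u\to v}(a)\ \propto\ h_u(a)\prod_{x\sim u,\ x\ne v}m_{x\to u}(a),
 \qquad\text{where}\qquad m_{x\to u}=A_{ux}\phi_{x\to u}.
\]
By permissiveness the normalizing constant is at least $c$. The map is therefore continuous, and has a fixed point by the Schauder--Tychonoff theorem. Fix one. Permissiveness also gives $c\le m_{u\to v}\le C$. Define probability vectors $\pi_v$ and matrices $\psi_{uv}$ by
\begin{equation}\label{eq:gauge}
 \pi_v(a)\propto h_v(a)\prod_{u\sim v}m_{u\to v}(a),
 \qquad
 \psi_{uv}(a,b)=\frac{z_{uv}A_{uv}(a,b)}{m_{v\to u}(a)\,m_{u\to v}(b)},
\end{equation}
where $z_{uv}=\phi_{u\to v}^{\mathsf T}A_{uv}\phi_{v\to u}$. The weights $(\pi,\psi)$ define the same Gibbs distributions as $(h,A)$. We have $\pi_v\ge c$, and the entries of $\psi_{uv}$ lie in $\{0\}\cup[c,C]$. Since $\pi_v=\phi_{v\to u}m_{u\to v}/z_{uv}$, the matrix
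\[
 P_{uv}(a,b)=\psi_{uv}(a,b)\,\pi_v(b)
\]
is stochastic. The Markov chain on $\T$ with marginals $\pi_v$ and transitions $P_{uv}$ is a Gibbs measure, and so it is the unique one. We denote it by $\PP$.

We use (U) only in the following form. If $f\ge0$ depends on spins at distance at least $r$ from $x$, and $\E f>0$, then
\begin{equation}\label{eq:evidence}
 \Big|\frac{\E[f\mid\sigma_x=a]}{\E f}-1\Big|\le C\varepsilon_r\qquad\text{for all }a\in[q].
\end{equation}
Indeed, the ratio is the probability of $\sigma_x=a$ after tilting $\PP$ by $f$, divided by $\pi_x(a)$. Both probabilities are averages of marginals under boundary conditions at distance $r$.

\subsection{Random circuits and edge insertion}

Consider a finite graph of maximum degree at most $\Delta$, with a finite state space at each vertex. A kernel \emph{acts on} a set $D$ if it reads and changes only the coordinates in $D$. We write $\|\Gamma\|$ for the largest absolute row sum of a complex kernel $\Gamma$.

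\begin{definition}
A \emph{circuit} is a finite family of gates. Gate $i$ has an anchor vertex, a random connected region $D_i$ containing the anchor, and a random time $\theta_i$. The time is uniform on $[0,1]$ for an \emph{early} gate and on $[1,2]$ for a \emph{late} gate. All regions and times are independent. For each value $D$ of its region, the gate has a Markov kernel $Q_{i,D}$ and a complex kernel $\Gamma_{i,D}$, both acting on $D$. For a product probability measure $\nu$, the value of the circuit is
\[
 \cZ(\nu)=\E\Big[\nu\prod_i\big(Q_{i,D_i}+\Gamma_{i,D_i}\big)\one\Big],
\]
where the product is taken in order of increasing time.
\end{definition}

For a nonnegative random quantity $f_i$ attached to each gate, we write
\[
 \langle f\rangle=\max_x\sum_i\E\big[\one\{x\in D_i\}\,f_i\big].
\]
The first ingredient says that small perturbations of a circuit of Markov kernels have a convergent expansion. The constant $L$ may be arbitrarily large. The proof is in Section~\ref{sec:circuits}.

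\begin{proposition}\label{prop:circuit}
For all $\gamma,L>0$ there are $\delta_*,C_*,c_*>0$, depending only on $\gamma,L,\Delta$, such that the following hold for circuits satisfying
\begin{equation}\label{eq:hyp}
 \langle e^{\gamma|D|}\rangle\le L,\qquad \langle\|\Gamma\|e^{\gamma|D|}\rangle\le\delta_* .
\end{equation}
\begin{enumerate}[(i)]
\item $\cZ(\nu)\ne0$ for every product probability measure $\nu$.
\item Let $\cZ$ and $\cZ'$ be the values of two such circuits that differ only in the kernels of gates whose regions always lie in a set $S$. Let $\nu$ and $\nu'$ be product measures that agree outside a set $V_0$. Then
\[
 \frac{\cZ'(\nu)\,\cZ(\nu')}{\cZ(\nu)\,\cZ'(\nu')}=e^{z}\qquad\text{for some $z$ with}\quad|z|\le C_*|S|e^{-c_*\dist(S,V_0)}.
\]
\end{enumerate}
\end{proposition}

Now let $G'$ be a finite subgraph of $G$, with the weights $(\pi,\psi)$ inherited from $G$. Orient each edge $e=(u,v)$ and call $v$ its anchor. The state of a vertex consists of its spin and one bit for each edge anchored at it. For $H\subseteq E(G')$, let $w_H$ be the measure on states under which the bits record $H$ and the spins have weight
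\[
 w_H(\sigma)=\prod_{v\in V(G')}\pi_v(\sigma_v)\prod_{uv\in H}\psi_{uv}(\sigma_u,\sigma_v).
\]
Thus $w_\emptyset$ is a product probability measure. The second ingredient is local insertion. It is proved in Sections~\ref{sec:tree} and~\ref{sec:insert}.

\begin{lemma}\label{lem:insert}
There are $\gamma,L>0$ such that for every $\delta>0$ there is an integer $r_0$ with the following property. Suppose that $G$ has girth at least $2r_0+4$. Then each edge $e$ of $G'$ has a nonnegative kernel $T_e$, acting on the ball of radius $r_0$ about its anchor, such that:
\begin{enumerate}[(i)]
\item $w_HT_e=w_{H\cup\{e\}}$ whenever $e\notin H$;
\item $T_e=\E[Q_{e,D_e}+\Gamma_{e,D_e}]$ for a family of gates with $\langle e^{\gamma|D|}\rangle\le L$ and $\langle\|\Gamma\|e^{\gamma|D|}\rangle\le\delta$.
\end{enumerate}
\end{lemma}

It is essential that $\gamma$ and $L$ do not depend on $\delta$. Let $\delta_*$ be given by Proposition~\ref{prop:circuit} for $\gamma$ and $L+(\Delta+1)e^{2\gamma}$. Apply Lemma~\ref{lem:insert} with $\delta=\delta_*/4$, and set $g=2r_0+4$.

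For a small constant $\delta_0\le\frac12$, call a circuit \emph{admissible} if it consists of the following gates.
\begin{itemize}
\item Early gates with mean kernel $(1-t_e)I+t_eT_e$, for any set of edges $e$, where $t_e\in\mathbb C$ is within $\delta_0$ of some $s_e\in[0,1]$.
\item At most one late gate for each vertex and each edge. It multiplies by a function of the spins there, with values within $2\delta_0$ of $1$.
\end{itemize}
For an early gate, we take $(1-s_e)I+s_eQ_{e,D}$ as the Markov part and $t_e\Gamma_{e,D}+(t_e-s_e)(Q_{e,D}-I)$ as the perturbation. The perturbation has norm at most $2\|\Gamma_{e,D}\|+2\delta_0$. For a late gate the Markov part is $I$. If $\delta_0$ is small enough, then \emph{Proposition~\ref{prop:circuit} applies to every admissible circuit}.

\subsection{Zero-freeness and counting}

\begin{proof}[Proof of zero-freeness in Theorem~\ref{thm:general}]
Let $G$ be finite. By Lemma~\ref{lem:insert}(i), applying the kernels $(1-t_e)I+t_eT_e$ to $w_\emptyset$ in any order gives
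\[
 \sum_{H\subseteq E}\ \prod_{e\in H}t_e\prod_{e\notin H}(1-t_e)\,w_H .
\]
Add late gates that multiply by $e^{\kappa_v(\sigma_v)}$ and $e^{\kappa_{uv}(\sigma_u,\sigma_v)}$. The value of the resulting circuit is
\begin{equation}\label{eq:Ztk}
 Z(\mathbf t,\kappa)=\sum_\sigma\prod_v\pi_v(\sigma_v)e^{\kappa_v(\sigma_v)}
 \prod_{uv\in E}\big(1-t_{uv}+t_{uv}\psi_{uv}(\sigma_u,\sigma_v)\big)e^{\kappa_{uv}(\sigma_u,\sigma_v)} .
\end{equation}
By Proposition~\ref{prop:circuit}(i), it is nonzero whenever every $|\kappa|$ is at most $\delta_0$ and every $t_e$ is within $\delta_0$ of $[0,1]$. Taking all $t_e=1$ proves the claim.
\end{proof}

For the algorithms we use the interpolation method in the following form~\cite{Bar16,PR17}.

\begin{lemma}\label{lem:interp}
Let $Y(\mathbf t)$ be a multi-affine polynomial in $N$ variables with $Y(0)=1$. For a set $F$ of variables, let $Y_F$ be obtained by setting the other variables to zero. Suppose that:
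\begin{enumerate}[(i)]
\item $Y_F$ factorizes over the components of $F$ in a given bounded-degree graph on the variables;
\item $Y_F$ can be computed in time $C^{|F|}$;
\item $Y(t,\dots,t)\ne0$ for all $t$ within a fixed distance of $[0,1]$.
\end{enumerate}
Then $Y(1,\dots,1)$ can be approximated within a factor $1\pm\varepsilon$ in deterministic time $(N/\varepsilon)^{O(1)}$.
\end{lemma}

\begin{proof}
By~\cite[Section 2.2]{Bar16} and (iii), it suffices to compute the Taylor coefficients of $\log Y(t,\dots,t)$ at $0$ up to order $O(\log(N/\varepsilon))$. By (i), each monomial of $\log Y(\mathbf t)$ has connected support. Hence the coefficient of order $k$ is
\[
 \sum_{F\text{ connected},\ |F|\le k}\ \sum_{F'\subseteq F}(-1)^{|F\setminus F'|}\,[t^k]\log Y_{F'}(t,\dots,t).
\]
There are at most $NC^k$ terms, and each takes time $C^k$ by (ii).
\end{proof}

\begin{proof}[Proof of the FPTAS in Theorem~\ref{thm:general}]
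Run $r$ iterations of belief propagation from the uniform vectors, and call the resulting messages $\tilde m$. Up to a constant factor, $\tilde m_{u\to v}(a)/m_{u\to v}(a)$ equals $\E[f\mid\sigma_v=a]$ for a positive function $f$ of the spins of $\T$ at distance $r+1$ from $v$. By~\eqref{eq:evidence}, it is constant in $a$ up to a factor $1\pm C\varepsilon_{r+1}$.

Define $\tilde\pi,\tilde\psi$ from $\tilde m$ as in~\eqref{eq:gauge}, choosing $z_{uv}$ so that $\sum_{a,b}\tilde\pi_u(a)\tilde\psi_{uv}(a,b)\tilde\pi_v(b)=1$. These rational weights are within a factor $1\pm C\varepsilon_{r+1}$ of $\pi,\psi$. Moreover, $Z$ is an explicit multiple of $Y(1,\dots,1)$, where
\[
 Y(\mathbf t)=\sum_\sigma\prod_v\tilde\pi_v(\sigma_v)\prod_{uv\in E}\big(1-t_{uv}+t_{uv}\tilde\psi_{uv}(\sigma_u,\sigma_v)\big).
\]
Conditions (i) and (ii) of Lemma~\ref{lem:interp} hold for the line graph of $G$. For (iii), compare $1-t+t\tilde\psi$ with $1-t+t\psi$. They are equal on the entries where $\psi=0$. On the other entries, $|1-t+t\psi|\ge c$ for $t$ near $[0,1]$. So if $r$ is a large enough constant, $Y(t,\dots,t)$ has the form~\eqref{eq:Ztk} with $|\kappa|\le\delta_0$, and does not vanish near $[0,1]$.
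\end{proof}

\subsection{Correlation decay}

\begin{proof}[Proof of~\eqref{eq:wsm} in Theorem~\ref{thm:general}]
Let $r=\dist(S,V\setminus\Lambda)$. We may assume that $r>r_0+1$. Let $\partial\Lambda$ be the outer boundary of $\Lambda$, and let $G'$ be the graph on $\Lambda\cup\partial\Lambda$ formed by the edges that meet $\Lambda$. Let $E_0$ consist of the edges of $G'$ whose anchor is within distance $r_0$ of $\partial\Lambda$. Let $V_0$ be the union of $\partial\Lambda$ and the endpoints of these edges. Then $\dist(S,V_0)\ge r-r_0-1$.

For $e\notin E_0$, the kernel $T_e$ does not change the spins on $\partial\Lambda$. So applying all these kernels to $w_{E_0}\one\{\sigma_{\partial\Lambda}=\tau\}$, in any order, gives a positive multiple of $\mu_\Lambda^\tau$. The starting measure is a nonnegative combination of the product measures $\nu_\zeta$, under which the bits record $E_0$, the spins on $V_0$ equal $\zeta$, and every other spin has law $\pi_v$.

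Fix spins $(a_x)_{x\in S}$, and for $S'\subseteq S$ put
\[
 f_{S'}=\prod_{x\in S'}\big(1+\delta_0\one\{\sigma_x=a_x\}\big).
\]
Let $\cZ_{S'}$ be the value of the admissible circuit that has the early gates $T_e$ for $e\notin E_0$, and late gates on $S$ multiplying by $f_{S'}$. These values are nonnegative, hence positive by Proposition~\ref{prop:circuit}(i). For every $\tau$, the expectation $\mu_\Lambda^\tau(f_{S'})$ is then a convex combination of the ratios $\cZ_{S'}(\nu_\zeta)/\cZ_\emptyset(\nu_\zeta)$.

These ratios lie in $[1,2^{|S|}]$. By Proposition~\ref{prop:circuit}(ii), their logarithms differ by at most $C|S|e^{-cr}$ as $\zeta$ varies. Hence $|\mu_\Lambda^\tau(f_{S'})-\mu_\Lambda^{\tau'}(f_{S'})|\le C^{|S|}e^{-cr}$. We conclude by using
\[
 \one\{\sigma_x=a_x\text{ for all }x\in S\}=\delta_0^{-|S|}\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}f_{S'}
\]
and summing over the $q^{|S|}$ choices of $(a_x)$.
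\end{proof}

\subsection{Homogeneous systems and sampling}

\begin{proof}[Proof of Theorems~\ref{thm:uniq} and~\ref{thm:count}]
The universal cover of a $\Delta$-regular graph is $\T_\Delta$, so (U) holds. By reversibility, $\rho(x,y)=\lambda^{\dist(x,y)}$. The sum in (S) is $\Delta(\Delta-1)^{K-1}\lambda^K$, which is at most $\frac12$ for large $K$. Theorem~\ref{thm:general} now gives everything except the sampler.

For the sampler we use self-reducibility~\cite{JVV86} along the circuit. Here $\pi$ and $\psi$ are fixed and have algebraic entries. By the construction in Sections~\ref{sec:tree} and~\ref{sec:insert}, the entries of the kernels $T_e$ belong to a fixed finite set of algebraic numbers, and are determined by the state near $e$.

Let $\nu$ be a product measure whose bits record $H$. Let $\cZ(\nu)$ be the value of the circuit with early gates $T_e$, $e\notin H$. Replace each $T_e$ by $(1-t_e)I+t_eT_e$ to obtain a polynomial $Y(\mathbf t)$. Lemma~\ref{lem:interp} applies to it. For (i), join two edges when their anchors are within distance $2r_0$, and note that the relative orders of disjoint sets of gates are independent. For (ii), average over the orders by dynamic programming on the subsets of $F$. Condition (iii) is Proposition~\ref{prop:circuit}(i). So $\cZ(\nu)$ has an FPTAS.

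Now give an initial state $X_0$, an ordering $e_1,e_2,\dots$ of $E$, and subsequent states $X_1,X_2,\dots$ the weight $w_\emptyset(X_0)\prod_iT_{e_i}(X_{i-1},X_i)$. After normalization the final spins have law $\mu$, by Lemma~\ref{lem:insert}(i). Reveal the spins of $X_0$ one at a time, and then reveal the pairs $(e_i,X_i)$ in order. There are $O(n)$ steps with $O(n)$ outcomes each. The conditional probability of an outcome is proportional to a known number times some $\cZ(\nu)$. Approximating these values within a factor $1\pm c\varepsilon/n$ gives total variation error at most $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:potts}]
The model is permissive, since $w>0$ or $q\ge\Delta+1$. Uniqueness on $\T_\Delta$ holds for $1\le w<e^{\beta_u}$ by the definition of $\beta_u$. For $1-q/\Delta<w<1$ it holds by~\cite[Theorem 1.1]{WXY26}. We have $\lambda=|w-1|/(w+q-1)$. So $(\Delta-1)\lambda<1$ exactly when $1-q/\Delta<w<1+q/(\Delta-2)$, and it is known that $e^{\beta_u}\le1+q/(\Delta-2)$; see~\cite{GSVY16}.

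The universal cover of a graph of maximum degree at most $\Delta$ is a subtree of $\T_\Delta$. By the symmetry between colors, a missing branch is equivalent to a branch with free boundary, which is a mixture of boundary conditions. Hence (U) and (S) pass to this subtree, with $\pi_v$ uniform. The preceding proofs apply.
\end{proof}

\section{A sparse coupling on the tree}\label{sec:tree}

Our aim in this section is to show that a change of spin at the root of a tree can be absorbed by changing at most one block of the spins at depth $R$.

\subsection{Correlations along a path}

For $x,y\in\T$, divide the path from $x$ to $y$ into consecutive pieces of length $K$, followed by a remainder shorter than $K$. Put $\eta=\Delta^{-K}/4$ and
\[
 \vartheta(x,y)=\prod_{\text{pieces, with ends }x',x''}\big(\rho(x',x'')+\eta\big).
\]
Then $\vartheta(x,y)=\vartheta(y,x)$ when $K$ divides $\dist(x,y)$. By (S),
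\begin{equation}\label{eq:theta}
 \sum_{y:\dist(x,y)=jK}\vartheta(x,y)\le(3/4)^j\qquad\text{for all }j\ge0 .
\end{equation}
Consequently all row sums and column sums of $\vartheta$ are at most $4\Delta^K$. We write $\osc f=\max f-\min f$.

\begin{lemma}\label{lem:path}
There is $C_0$ such that the following holds for all large $s$. Let $\mathcal E$ be an event of positive probability that fixes the spins on a finite set at distance at least $s$ from the path between $x$ and $y$. Then, for all $f,f':[q]\to\mathbb R$,
\[
 \big|\Cov\big(f(\sigma_x),f'(\sigma_y)\mid\mathcal E\big)\big|\le C_0\,\vartheta(x,y)\osc f\,\osc f' .
\]
\end{lemma}

\begin{proof}
Given $\mathcal E$, the spins along the path $x=x_0,x_1,\dots,x_k=y$ form a Markov chain. Its $i$th transition matrix is obtained by normalizing the rows of $P_{x_{i-1}x_i}(a,b)\,l_i(b)$. Here $l_i(b)$ is the probability, given $\sigma_{x_i}=b$, of the part of $\mathcal E$ beyond the edge $x_{i-1}x_i$. By~\eqref{eq:evidence}, $l_i$ is constant up to a factor $1\pm C\varepsilon_s$. So the kernel across a piece of length $K$ is within $C\varepsilon_s$ of the unconditioned kernel.

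Measure functions modulo constants by their standard deviation under $\pi_{x_i}$. This norm is equivalent to $\osc$. The unconditioned kernel across a piece from $x'$ to $x''$ has norm $\rho(x',x'')$. For large $s$, the conditioned kernel therefore has norm at most $\rho(x',x'')+\eta$. The kernel across the remainder does not increase $\osc$. Hence the function $\E[f'(\sigma_y)\mid\sigma_x=\cdot\,,\mathcal E]$ has oscillation at most $C_0\vartheta(x,y)\osc f'$, and the claim follows.
\end{proof}

\subsection{The coupling}

Let $\cT\subseteq\T$ be a subtree with root $y$ and depth at most $R$, and let $s<R$. Let $\xi$ denote the spins of $\cT$ at depth $R$. For a vertex $x\in\cT$ at depth $R-s$, the \emph{block} of $x$ is the set of its descendants in $\cT$ at depth $R$. Let $\alpha$ be the law of $\xi$ under $\PP$, and $\alpha^a$ its law given $\sigma_y=a$. By permissiveness, these laws have full support.

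\begin{lemma}\label{lem:coupling}
There are constants $s<R$ and weights $p(y,x)>0$ for the pairs of vertices of $\T$ at distance $R-s$, with the following properties. The weight $p(y,x)$ depends only on the corresponding non-backtracking walk in $G$, and
\begin{equation}\label{eq:psums}
 \sum_xp(y,x)\le\frac1{8\Delta^{s}},\qquad\sum_yp(y,x)\le\frac1{8\Delta^{s}} .
\end{equation}
Moreover, for every $\cT$ as above and all $a,a'\in[q]$, there is a coupling $J_{a,a'}$ of $\alpha^a$ and $\alpha^{a'}$ such that:
\begin{enumerate}[(i)]
\item $J_{a,a'}(\xi,\xi')=J_{a',a}(\xi',\xi)$;
\item the two configurations differ in at most one block;
\item given any value of the first configuration, they differ in the block of $x$ with probability at most $p(y,x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\epsilon=C\varepsilon_s$ for the bound in~\eqref{eq:evidence}. We will take $s$ large, so that in particular $\epsilon\le\frac12$, and then $R=s+jK$ with $j$ large. For a function $F$ of $\xi$, let $\delta_xF$ be the largest change in $F$ caused by changing the block of $x$.

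\emph{Step 1: the influence of one block.}
Let $\xi_x$ be the spins in the block of $x$, and let $l_x(b)=\PP(\xi_x\mid\sigma_x=b)/\PP(\xi_x)$. By~\eqref{eq:evidence}, $|l_x-1|\le\epsilon$. Let $\mathcal E$ fix the spins in some of the other blocks, and let $z$ be the root or another vertex at depth $R-s$. Then
\[
 \E[f(\sigma_z)\mid\mathcal E,\xi_x]-\E[f(\sigma_z)\mid\mathcal E]
 =\frac{\Cov(l_x(\sigma_x),f(\sigma_z)\mid\mathcal E)}{\E[l_x(\sigma_x)\mid\mathcal E]} .
\]
The path from $x$ to $z$ stays at distance at least $s$ from depth $R$. So Lemma~\ref{lem:path} gives
\begin{equation}\label{eq:block}
 \delta_x\,\E[f(\sigma_z)\mid\mathcal E,\xi_x]\le8C_0\,\epsilon\,\vartheta(x,z)\osc f .
\end{equation}

\emph{Step 2: the blocks satisfy Dobrushin's condition.}
Given all the other blocks, the law of $\xi_z$ has density $\E[l_z(\sigma_z)\mid\text{other blocks}]$ with respect to its marginal. Apply~\eqref{eq:block} with $f=l_z$. Changing the block of $x$ changes this law, in total variation, by at most
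\[
 \mathcal I(x,z):=16C_0\,\epsilon^2\,\vartheta(x,z).
\]
Fix $s$ so large that all row and column sums of $\mathcal I$, as a matrix on $\T$, are at most $\frac12$. Then $\mathcal N=\sum_{k\ge0}\mathcal I^k$ has row and column sums at most $2$.

Let $E_z$ be the conditional expectation under $\alpha$ given all blocks except that of $z$, and let $\mathcal L=\sum_z(E_z-I)$. We have $\delta_zE_zF=0$, and $\delta_xE_zF\le\delta_xF+\mathcal I(x,z)\delta_zF$ for $x\ne z$. Apply these bounds to the powers of $I+u\mathcal L$ and let $u\to0$. This gives the entrywise inequality $\delta(e^{t\mathcal L}F)\le e^{t(\mathcal I-I)}\delta F$ between vectors indexed by blocks. Hence, if $\alpha(F)=0$, the function $U=\int_0^\infty e^{t\mathcal L}F\,dt$ satisfies
\begin{equation}\label{eq:poisson}
 -\mathcal LU=F,\qquad\delta_xU\le\sum_z\mathcal N(x,z)\,\delta_zF .
\end{equation}

\emph{Step 3: the coupling.}
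Take $F=(\alpha^{a'}-\alpha^a)/\alpha$. Then $F=\E[f(\sigma_y)\mid\xi]$, where $f=\one_{a'}/\pi_y(a')-\one_a/\pi_y(a)$. By~\eqref{eq:block}, $\delta_zF\le C_1\vartheta(z,y)$ for a constant $C_1$ that does not depend on $j$. Define
\[
 p(y,x)=2C_1\sum_{z\in\T:\ \dist(z,y)=jK}\mathcal N(x,z)\,\vartheta(z,y),
\]
so that $\delta_xU\le p(y,x)/2$. By~\eqref{eq:theta}, both sums in~\eqref{eq:psums} are at most $4C_1(3/4)^j$. We fix $j$ so that~\eqref{eq:psums} holds.

If $\xi\ne\xi'$ differ only in the block of $x$, set
\[
 J_{a,a'}(\xi,\xi')=\alpha(\xi)\,\alpha(\xi'_x\mid\xi\text{ off the block of }x)\,\big(U(\xi')-U(\xi)\big)_+ .
\]
Set the other off-diagonal entries to zero. Since $\alpha\le2\alpha^a$ by~\eqref{eq:evidence}, the sum of these entries over $\xi'_x$ is at most $p(y,x)\alpha^a(\xi)$. This gives (iii). It also allows us to choose nonnegative diagonal entries so that the first marginal is $\alpha^a$.

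The product of the first two factors is symmetric in $\xi$ and $\xi'$. So the mass entering $\xi$, minus the mass leaving it, equals
\[
 \alpha(\xi)\sum_x(U-E_xU)(\xi)=\alpha^{a'}(\xi)-\alpha^a(\xi),
\]
by~\eqref{eq:poisson}. Thus the second marginal is $\alpha^{a'}$. Exchanging $a$ and $a'$ changes the sign of $U$, which transposes the off-diagonal entries. The diagonal entries then agree as well, because they are determined by either marginal. This proves (i).
\end{proof}

\section{Inserting an edge}\label{sec:insert}

We now prove Lemma~\ref{lem:insert}. Fix $s,R,p$ from Lemma~\ref{lem:coupling}. Let $M$ be a large integer and put $r_0=MR$. Since $G$ has girth at least $2r_0+4$, every ball of radius $r_0+1$ induces a tree.

\subsection{The insertion kernel}

Let $e=(u,v)$ be the edge to be inserted, and let $H\not\ni e$ be the set of edges already present.

\begin{definition}
A \emph{call} at a vertex $y$ comes with an edge by which $y$ was reached, an old spin $a$, and a new spin $a'$. Let $\cT_y$ be the tree of non-backtracking walks in $H$, of length at most $R$, that leave $y$ by its other edges. The call does the following.
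\begin{enumerate}
\item It reads the old spins $\xi$ at depth $R$ in $\cT_y$, and replaces them by $\xi'$ with probability $J_{a,a'}(\xi,\xi')/\alpha^a(\xi)$.
\item It draws new spins at depths $1,\dots,R-1$ from $\PP(\,\cdot\mid\sigma_y=a',\xi')$.
\item If $\xi'\ne\xi$, it issues a call at every vertex of the block in which they differ.
\end{enumerate}
A \emph{forward run} draws a new spin at $v$ from $P_{uv}(\sigma_u,\cdot)$ and issues a call at $v$, reached by $e$. A \emph{backward run} does the same, but draws the new spin from $\pi_v$. A run is aborted as soon as more than $M$ calls have been issued. Otherwise it \emph{succeeds}.
\end{definition}

Runs are defined from every spin configuration, and stay within distance $r_0$ of $v$. Let $\mathsf F(\sigma,\sigma')$ be the probability that a forward run from $\sigma$ succeeds with output $\sigma'$. Define $\mathsf B(\sigma',\sigma)$ likewise for a backward run from $\sigma'$.

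\begin{lemma}\label{lem:balance}
For all $\sigma$ and $\sigma'$, we have $w_H(\sigma)\,\mathsf F(\sigma,\sigma')=w_{H\cup\{e\}}(\sigma')\,\mathsf B(\sigma',\sigma)$.
\end{lemma}

\begin{proof}
The pair $(\sigma,\sigma')$ determines the calls of a run taking one to the other, and these calls are the same in both directions. So we may assume that there are at most $M$ calls and that $\sigma,\sigma'$ are consistent with them.

The trees $\cT_y$ of the calls are edge-disjoint. Their union is a tree rooted at $v$ that avoids $u$. By the girth assumption, it contains every edge of $H$ incident to a vertex whose spin changes. Write $\PP_y(\sigma)$ for the product of the transition probabilities along the edges of $\cT_y$. Then there is a common factor $W$ such that
\[
 w_H(\sigma)=W\,\pi_v(\sigma_v)\prod_y\PP_y(\sigma),\qquad
 w_{H\cup\{e\}}(\sigma')=W\,P_{uv}(\sigma_u,\sigma'_v)\prod_y\PP_y(\sigma').
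\]
Multiply $\PP_y(\sigma)$ by the probability that the call at $y$ produces $\sigma'$ on $\cT_y$. The result is
\[
 J_{a,a'}(\xi,\xi')\ \PP(\sigma_{\rm int}\mid a,\xi)\ \PP(\sigma'_{\rm int}\mid a',\xi'),
\]
where ``int'' refers to depths $1,\dots,R-1$. By Lemma~\ref{lem:coupling}(i), this is symmetric in $\sigma$ and $\sigma'$. The remaining factors on both sides equal $W\pi_v(\sigma_v)P_{uv}(\sigma_u,\sigma'_v)$.
\end{proof}

Let $\mathsf b(\sigma')=\sum_\sigma\mathsf B(\sigma',\sigma)$ be the probability that a backward run from $\sigma'$ succeeds. It is at least $7/8$ by~\eqref{eq:psums}. We let $T_e$ read $H$ from the bits, switch on the bit of $e$, and act on the spins by
\[
 T_e(\sigma,\sigma')=\mathsf F(\sigma,\sigma')/\mathsf b(\sigma').
\]
Summing Lemma~\ref{lem:balance} over $\sigma$ proves Lemma~\ref{lem:insert}(i).

\subsection{A region that does not depend on the spins}

The factor $1/\mathsf b(\sigma')$ is the expected number $N$ of independent backward runs from $\sigma'$ that are needed to obtain a success. So $T_e$ can be realized as follows. Perform a forward run, and give weight $0$ if it is aborted. Otherwise keep its output $\sigma'$, perform backward runs from $\sigma'$ as tests only, and give weight $N$.

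We implement step 1 of a call by thinning. The call first \emph{proposes} at most one non-backtracking walk of length $R-s$ in $G'$, continuing the edge by which $y$ was reached. The walk to $x$ is proposed with probability $p(y,x)$. If it lies in $H$, the block of $x$ is changed to $\xi'\ne\xi$ with probability
\[
 \frac{J_{a,a'}(\xi,\xi')}{p(y,x)\,\alpha^a(\xi)} .
\]
These probabilities sum to at most $1$ by Lemma~\ref{lem:coupling}(iii).

Define the \emph{potential calls} of a run from the proposals alone. The call at $v$ is one. If a potential call proposes a walk, then all non-backtracking continuations of that walk by $s$ steps in $G'$ are potential calls, each with its own independent proposal. The potential calls contain the actual ones, and do not depend on the spins or on $H$. Let $X$ be their number, and let $D^\circ_e$ be the union of the balls of radius $R$ around their endpoints.

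\begin{lemma}\label{lem:moment}
There are $\gamma_0,L_0>0$, independent of $M$, such that $\E e^{\gamma_0X}\le2$ and
\[
 \sum_e\E\big[\one\{x\in D_e^\circ\}\,e^{\gamma_0X}\big]\le L_0\qquad\text{for every vertex }x.
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:psums}, $X$ is dominated by the total progeny $\bar X$ of a branching process in which an individual has $\Delta^s$ children with probability $\Delta^{-s}/8$, and none otherwise. This process is subcritical with bounded offspring. So we can choose $\gamma_0>0$ such that $\varphi=\E e^{\gamma_0\bar X}$ satisfies $e^{\gamma_0}\varphi^{\Delta^s}\le2$.

A potential call of generation $k$ corresponds to a walk made of $e$ followed by $k$ pairs, each consisting of a proposed walk and $s$ further steps. Its probability is the product of the $k$ weights $p$. Fix the endpoint, and sum over such walks and over $e$, working backward from the endpoint. By the second bound in~\eqref{eq:psums}, the total is at most $\Delta8^{-k}$.

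Given such a walk, $X$ is dominated by $k$ plus a sum of $k\Delta^s+1$ independent copies of $\bar X$. So the conditional expectation of $e^{\gamma_0X}$ is at most $2^{k+1}$. Finally, $x\in D_e^\circ$ requires a potential call to end at one of the at most $\Delta^{R+1}$ vertices within distance $R$ of $x$. Hence we may take $L_0=\Delta^{R+2}\sum_{k\ge0}8^{-k}2^{k+1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:insert}(ii)]
Call a run \emph{large} if it has more than $M$ potential calls. A run that is not large succeeds from every state. Draw the proposals of the forward run, and those of the backward runs up to and including the first one that is not large. Let $\cS$ be the total number of potential calls in these runs, and let $D_e$ be the union of their regions. Then $D_e$ is connected, it contains $u$ and $v$, and $|D_e|\le\Delta^{R+1}\cS$.

Take $M$ so large that $\E[e^{\gamma_0\bar X};\bar X>M]\le\frac12$. Suppose that $k$ backward runs are drawn, so that $k-1$ of them are large. Single out one of the $k+1$ runs whose region contains $x$, and apply Lemma~\ref{lem:moment} to it. The other runs contribute a factor of at most $16\cdot2^{-k}$. Therefore
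\begin{equation}\label{eq:total}
 \langle e^{\gamma_0\cS}\rangle\le\sum_{k\ge1}(k+1)\cdot16\cdot2^{-k}L_0=48L_0 .
\end{equation}

Given the proposals, the weighted procedure is a kernel acting on $D_e$. Compare it with the Markov kernel that switches on the bit of $e$, performs the forward run, and leaves the spins unchanged if that run is aborted. The two kernels are equal if no run is large. In all cases $N\le\cS$. So their difference has norm at most $\cS\,\one\{\cS>M\}$. Let $Q_{e,D}$ and $\Gamma_{e,D}$ be the conditional expectations, given $D_e=D$, of the Markov kernel and of the difference.

Put $\gamma=\gamma_0/(2\Delta^{R+1})$ and $L=48L_0$. Neither depends on $M$. By~\eqref{eq:total},
\[
 \langle e^{\gamma|D|}\rangle\le L,\qquad
 \langle\|\Gamma\|e^{\gamma|D|}\rangle\le L\,\sup_{k>M}ke^{-\gamma_0k/2}.
\]
The last quantity is at most $\delta$ when $M$ is large.
\end{proof}

\section{A cluster expansion for random circuits}\label{sec:circuits}

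It remains to prove Proposition~\ref{prop:circuit}. We use a large integer $\ell$ and a small constant $a>0$, both chosen below, and we assume $\delta_*\le1$. A gate is \emph{short} if $|D_i|\le\ell$, and \emph{long} otherwise. Gate $j$ \emph{feeds} gate $i$ if $\theta_j<\theta_i$ and $D_j\cap D_i\ne\emptyset$. A \emph{descent} is a sequence of one or more gates in which each gate is fed by the next.

\subsection{The polymer representation}

Expand the product in $\cZ(\nu)$ by choosing $\Gamma$ for the gates of a set $F$ and $Q$ for the others. Let $A(F)$ be the set of ends of descents starting in $F$.

The gates outside $A(F)$ can be deleted from this term. To see this, apply the kernels to the function $\one$ from the last to the first. At each stage the current function depends only on the regions of the later gates of $A(F)$. A gate outside $A(F)$ is Markov and acts away from these regions, so it leaves the function unchanged. Write $\Phi_{F,A}$ for the product restricted to the gates of $A$. Then $|\Phi_{F,A}|\le\prod_{i\in F}\|\Gamma_{i,D_i}\|$.

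Given the times and regions, a triple $(F,A,\Lambda)$ of sets of gates with $F\subseteq A$ and $\Lambda\cap A=\emptyset$ is a \emph{diagram} if:
\begin{enumerate}[(a)]
\item every gate of $A$ is the end of a descent inside $A$ that starts in $F$;
\item every gate of $\Lambda$ is long and feeds a gate of $A$;
\item no short gate outside $A\cup\Lambda$ feeds a gate of $A$.
\end{enumerate}
We have $A=A(F)$ exactly when (a) holds and no gate outside $A$ feeds a gate of $A$. Inclusion--exclusion over the \emph{long} gates that do so gives
\begin{equation}\label{eq:diagrams}
 \cZ(\nu)=\sum_{F,A,\Lambda}(-1)^{|\Lambda|}\,\E\big[\one\{(F,A,\Lambda)\text{ is a diagram}\}\,\Phi_{F,A}\big].
\end{equation}

The \emph{support} of a diagram is the union of the regions of $A\cup\Lambda$. A \emph{polymer} is a nonempty set of vertices that is connected when vertices at distance at most $2\ell$ are joined. Two polymers are \emph{compatible} if their distance exceeds $2\ell$. For a polymer $Y$, let $\omega(Y)$ be the contribution to~\eqref{eq:diagrams} of the diagrams with support exactly $Y$.

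\begin{lemma}\label{lem:polymer}
The value $\cZ(\nu)$ is the sum of $\prod_k\omega(Y_k)$ over all families $\{Y_k\}$ of pairwise compatible polymers. The weight $\omega(Y)$ depends on $\nu$ only through its marginal on $Y$, and on the kernels only through those that act on subsets of $Y$.
\end{lemma}

\begin{proof}
In a term of~\eqref{eq:diagrams}, condition on the times and regions of the gates in $A\cup\Lambda$. Split the support into maximal polymers. Each of these gates belongs to one polymer. Conditions (a) and (b) factorize over the polymers. So does $\Phi_{F,A}$, because $\nu$ is a product measure.

The conditional probability of (c) is
\[
 \prod_{j\notin A\cup\Lambda}\big(1-\Pr(j\text{ is short and feeds a gate of }A)\big).
\]
A short gate can feed a gate of a polymer only if its anchor is within distance $\ell$ of that polymer. This holds for at most one of the polymers. If $j$ belongs to one polymer, then its anchor lies in that polymer, so it fails for all the others. Hence this probability factorizes too.

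Conversely, diagrams with compatible supports use disjoint sets of gates, since every region contains its anchor. So they combine into a single term. The last assertion is clear from the definition of $\omega$.
\end{proof}

\subsection{Bounding the polymer weights}

\begin{lemma}\label{lem:KP}
There are $\ell,a,\delta_*>0$, depending only on $\gamma,L,\Delta$, such that under~\eqref{eq:hyp},
\[
 \sum_{Y\ni x}|\omega(Y)|\,e^{a|Y|}\le\frac{a}{2\Delta^{2\ell+1}}\qquad\text{for every vertex }x .
\]
\end{lemma}

\begin{proof}
Put $b=\gamma/4$, and assume $a\le b$. For a gate with region $D$, define
\[
 \chi=\|\Gamma\|\,e^{a|D|},\qquad
 \beta=\begin{cases}e^{a|D|}-1&\text{if the gate is short,}\\ 2e^{a|D|}&\text{if it is long.}\end{cases}
\]

\emph{Step 1: reduction to marked gates.}
Fix the times and regions. By (a) and (c), a diagram is determined by $F$, the long gates of $A\setminus F$, and $\Lambda$. Bound $e^{a|Y|}$ by the product of $e^{a|D_i|}$ over $A\cup\Lambda$. For each short gate of $A\setminus F$, write this factor as $1+\beta$ and expand. Let $F'$ consist of the short gates for which $\beta$ is chosen, together with all long gates of $(A\setminus F)\cup\Lambda$. The factor $2$ in $\beta$ records whether a long gate lies in $A$ or in $\Lambda$. We obtain
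\begin{equation}\label{eq:marked}
 \sum_{Y\ni x}|\omega(Y)|\,e^{a|Y|}\le\E\sum_{(F,F')}\ \prod_{i\in F}\chi_i\prod_{i\in F'}\beta_i .
\end{equation}
The sum is over the pairs that arise in this way from a diagram whose support is a polymer containing $x$.

\emph{Step 2: witnesses.}
A \emph{chain} is a sequence of gates with monotone times in which consecutive regions intersect. We use two kinds of \emph{branches} attached at a vertex $y$.
\begin{itemize}
\item A branch of the first kind is a decreasing chain whose first region contains $y$, and whose last gate lies in $F'$.
\item A branch of the second kind is a possibly empty decreasing chain whose first region contains $y$, followed by a nonempty increasing chain whose last gate lies in $F$. The first region of the increasing chain is within distance $2\ell$ of the last region of the decreasing one, or of $y$ if the decreasing one is empty.
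\end{itemize}
A \emph{witness} is a family of branches, with all gates distinct, that contains $F\cup F'$. Its first branch is of the second kind and is attached at $x$. Every other branch is attached at a vertex in the region of a gate of an earlier branch.

Every pair in~\eqref{eq:marked} has a witness. For $i\in F$, let $A_i$ be the set of ends of descents from $i$ inside $A\cup\Lambda$. These sets cover $A\cup\Lambda$. The support is a polymer containing $x$. So we can order $F$ as $i_1,i_2,\dots$ in such a way that some region of $A_{i_1}$ contains $x$, and each later $A_{i_k}$ has a region within distance $2\ell$ of a region of an earlier one.

Start with a reversed descent from a gate containing $x$ up to $i_1$. For $k\ge2$, follow a descent from an earlier gate of $F$, a jump of length at most $2\ell$, and a reversed descent up to $i_k$. If the two descents share a gate, shortcut at the last shared gate of the reversed one. Add the part of this sequence after its last gate that is already in the witness. If nonempty, this part is a branch of the second kind. Finally, for each gate of $F'$ not yet included, add in the same way the last part of a descent from $F$ to that gate.

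\emph{Step 3: summing over branches.}
We bound~\eqref{eq:marked} by a union bound over witnesses in which each gate is labeled $F$, $F'$, or neither. The gates of a witness are distinct, so their regions and times are independent. The times of $k$ given gates are in a prescribed order with probability at most $2^k/k!$. Indeed, with $k_1$ early gates and $k_2$ late gates the probability is at most $1/(k_1!\,k_2!)$.

We first sum over a single branch, giving each of its gates an extra factor $e^{b|D|}$. For a gate other than the last, we sum over its label and over the vertex of its region from which the branch continues. This costs at most
\[
 \big\langle(1+\chi+\beta)\,|D|\,e^{b|D|}\big\rangle\le L_1:=\frac{12(L+1)}{\gamma},
\]
by~\eqref{eq:hyp} and the inequality $|D|\le e^{b|D|}/b$. So all chains from a given vertex contribute at most $\sum_k(2L_1)^k/k!=e^{2L_1}$. If the last gate carries a weight $f$ instead, the nonempty chains contribute at most $2e^{2L_1}\langle fe^{b|D|}\rangle$.

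Therefore the branches of the first kind at a given vertex have total weight at most
\[
 W_1=2e^{2L_1}\big\langle\beta e^{b|D|}\big\rangle\le2e^{2L_1}L\Big(\frac{2a}{\gamma}+2e^{-\gamma\ell/2}\Big).
\]
A ball of radius $2\ell$ has at most $\Delta^{2\ell+1}$ vertices. So the branches of the second kind have total weight at most
\[
 W_2=2e^{4L_1}\Delta^{2\ell+1}\big\langle\chi e^{b|D|}\big\rangle\le2e^{4L_1}\Delta^{2\ell+1}\delta_* .
\]
Choose $\ell$ large and $a$ small so that $W_1\le b/2$. Then choose $\delta_*$ so that $W_2\le\min\{b/2,\ a/(2\Delta^{2\ell+1})\}$.

\emph{Step 4: summing over witnesses.}
Consider a branch at a given vertex, together with all branches attached to it directly or indirectly. We claim that such structures have total weight at most $b$, and argue by induction on the depth of nesting. By the inductive hypothesis, the unordered families of structures attached at one vertex have total weight at most $e^b$. So everything attached to a gate with region $D$ contributes at most $e^{b|D|}$. This is the extra factor included in Step 3, and hence the total is at most $W_1+W_2\le b$.

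The first branch of a witness is of the second kind. Therefore~\eqref{eq:marked} is at most $W_2$, as required.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:circuit}]
A polymer incompatible with $Y$ contains one of the at most $\Delta^{2\ell+1}|Y|$ vertices within distance $2\ell$ of $Y$. So Lemma~\ref{lem:KP} gives
\[
 \sum_{Y'\text{ incompatible with }Y}|\omega(Y')|\,e^{a|Y'|}\le\frac a2|Y| .
\]
This is the hypothesis of the Koteck\'y--Preiss theorem~\cite{KP86}, with both of its weight functions equal to $a|Y|/2$. The theorem says that the partition function in Lemma~\ref{lem:polymer} is nonzero, which proves (i).

It also expresses a logarithm of $\cZ(\nu)$ as a sum $\sum_{\mathcal C}\Psi(\mathcal C)$ over clusters. A cluster is a set of polymers whose incompatibility graph is connected, and $\Psi(\mathcal C)$ depends only on the weights of the polymers in $\mathcal C$. Writing $\|\mathcal C\|$ for the total size of these polymers, the theorem gives, for every vertex $x$,
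\[
 \sum_{\mathcal C\text{ incompatible with }\{x\}}|\Psi(\mathcal C)|\,e^{a\|\mathcal C\|/2}\le\frac a2 .
\]

For (ii), take the alternating sum of the four expansions. By the last assertion of Lemma~\ref{lem:polymer}, a cluster cancels unless it meets both $S$ and $V_0$. A cluster that meets both has $\|\mathcal C\|\ge\dist(S,V_0)/(2\ell)$. Summing the last display over $x\in S$ bounds the alternating sum by $2a|S|e^{-a\dist(S,V_0)/(4\ell)}$.
\end{proof}

\end{document}
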